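\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=false,pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{observation}[thm]{Observation}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cx}{\mathbb C}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\Tw}{\mathsf E}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SO}{\operatorname{SO}}
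\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ii}{\mathrm i}
\newcommand{\td}{t_{\mathrm{diff}}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Charge-conserving circuits form designs in diffusive time]{Charge-conserving random circuits form unitary designs in diffusive time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random circuits on $n$ qubits whose gates conserve the number of particles. At densities bounded away from $0$ and $1$, we prove that they form approximate unitary $k$-designs after $kL^2$ gates per site on a box of side $L$, and after $k$ gates per site on the complete graph, up to powers of $\log(nk)$. For fixed $k$ both bounds are optimal up to these logarithms. The proof goes through a logarithmic Sobolev inequality, which removes the volume factor present in bounds derived from the spectral gap.
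\end{abstract}

\maketitle

\section{Introduction}

A random quantum circuit applies independent random gates, one after another, to pairs of qubits. Such circuits serve as models of chaotic many-body dynamics, and a basic question is how long it takes before the circuit resembles a uniformly random unitary. The circuit is called an approximate \emph{$k$-design} when $k$ parallel uses of it cannot reveal the difference.

Physical systems usually conserve something, and the simplest conserved quantity is a charge. Think of a qubit in the state $1$ as a particle and of a qubit in the state $0$ as a hole. In the basis $00,01,10,11$, a gate conserving the number of particles has the form
\[
\begin{pmatrix} e^{\ii\alpha}&&\\ &U&\\ &&e^{\ii\beta}\end{pmatrix},\qquad U\in \mathrm U(2).
\]
It can move something only when it finds a particle next to a hole. Elsewhere it merely adds a phase. The dynamics is therefore both conservative and constrained.

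Circuits with no conservation law are well understood. They form designs in polynomial time \cite{BHH}, their spectral gap can be bounded independently of $k$ \cite{CHHLMT,BaerHaah}, and a polylogarithmic depth is enough, first for specially arranged circuits \cite{SHH} and then for unstructured ones \cite{LaRacuente}.

With a conserved charge much less is known. Local gates do not generate all charge-conserving unitaries \cite{Marvian}, although low moments do not see the obstruction \cite{HFCL,LHM,MSSY}. Hearth, Flynn, Chandran and Laumann \cite{HFCL} showed that on a box $[L]^d$ the design time is at least diffusive, of order $L^2$. They conjectured that the spectral gap is of order $L^{-2}$, which would give the upper bound $kL^{d+2}$. Li, Zheng and Liu \cite{LZL} proved polynomial convergence for $k=2$, for a related ensemble. More recently, Yada \cite{Yada} analyzed the gap on the whole Hilbert space and found a bottleneck slower than charge transport; see also \cite{LiangZhu} for the gap of a chain with $\SU(2)$ symmetry.

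To our knowledge all the upper bounds so far, proven or conjectured, are obtained from the spectral gap. Passing from the gap to the design time costs a factor $nk$, where $n$ is the number of qubits. Even a diffusive gap thus leaves the design time anywhere between $L^2$ and $L^{d+2}$ on a box, and between $\log n$ and $n$ on the complete graph.

We show that at positive density the lower end is the correct one, up to logarithms. Measuring time in gates per site, Theorem \ref{thm:design} states that
\[
\text{design time}\;\le\; C\,k\,(\log nk)^{a}\times
\begin{cases} L^2&\text{on }[L]^d,\\ 1&\text{on the complete graph,}\end{cases}
\]
for all $k\le 2^{\sqrt n}$, where $a$ is an absolute constant. In other words, the circuit becomes a design almost as soon as the density profile has become flat.

The input may be any state, possibly entangled with a reference system, as long as its density lies in $[\delta,1-\delta]$ for a fixed $\delta>0$. This subspace contains all but an exponentially small fraction of the Hilbert space. We prove nothing about dilute inputs, and some restriction is natural: two particles alone on the complete graph need a time of order $n$ just to meet. The error is measured in diamond norm, as in \cite{HFCL}, and the gates are placed at independent random edges.

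Our relaxation time bounds borrow two notions from the work of Shapira \cite{Shapira} on kinetically constrained lattice gases. There, a small \emph{mobile cluster} of vacancies is used in order to carry out a forbidden exchange, after which all auxiliary steps are undone. These \emph{multistep moves} allow a comparison with simpler dynamics. In a closed system the clusters are first created by a random rearrangement of the sites, and the model is then compared with the exclusion process on the complete graph. Here the mobile cluster is a particle together with a hole. We use it to carry out rotations that depend on the entire configuration, and the simpler dynamics is Kac's walk on the unitary group of a charge sector.

\subsection{Structure of the paper}

Section \ref{sec:model} defines the circuits and the two geometries.

Section \ref{sec:moves} formulates multistep moves in an arbitrary representation and gives two comparison lemmas. The framework is that of comparison on groups \cite{DSC93} and of Kazhdan constants \cite{Kassabov}, which was applied to circuits in \cite{CHHLMT}. The second lemma concerns a parallel version of Kac's walk, as in \cite{LQSYZ}, and uses the squaring argument of \cite{Knabe}.

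The next two sections bound the relaxation time on the complete graph. Section \ref{sec:small} gives a crude polynomial bound, needed only for small sets of sites. It borrows the commutator trick of \cite{Barrington} and the random routing of \cite{VB}. Section \ref{sec:dense} improves this to a polylogarithmic bound at positive density. It uses small-bias hashing \cite{NaorNaor}, computation in registers with unknown content \cite{BenOrCleve}, and Feistel rounds \cite{LubyRackoff}.

Section \ref{sec:lsi} contains the logarithmic Sobolev inequality, which is what removes the volume factor. As in the classical theory of conservative dynamics \cite{LuYau}, the entropy is decomposed over scales. The main observation is that merging two halves of a block, \emph{chosen at random}, involves an entropy of only $O(k\log nk)$, whatever the size of the block. The relaxation time is then enough to control each scale. Bounds of the type ``gap divided by the logarithm of an index'' go back to \cite{DSC96}, and to \cite{GaoRouze} in the quantum setting. Entropy decay was used for designs without symmetry in \cite{LaRacuente}.

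The bound on the design time is deduced in Section \ref{sec:design}. The last section lists some questions.

\section{The model}\label{sec:model}

\subsection{Notation}

\begin{itemize}[leftmargin=*]
\item $\Lambda$ is a set of $n$ sites. A configuration on $B\subset\Lambda$ is an element $x\in\{0,1\}^B$, and $x^{ij}$ is obtained from $x$ by exchanging the sites $i$ and $j$.
\item $V_w^B$ is the set of configurations on $B$ with $w$ particles, and $V_w=V_w^\Lambda$. The number $w$, and the configurations in $V_w^B$, are \emph{$\delta$-dense} if $\delta|B|\le w\le(1-\delta)|B|$.
\item Configurations label the basis of $\cH=(\Cx^2)^{\otimes\Lambda}$. The span of the $\delta$-dense ones is $\cH_\delta$.
\item For a set $V$ of configurations on $B$, the groups $\mathrm U(V)$ and $\SU(V)$ act on the span of $V$. They fix the other configurations on $B$ and act trivially on the sites outside $B$. We put
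\[
\cU_B=\prod_w \mathrm U(V_w^B),\qquad \cK_B=\prod_w\SU(V_w^B).
\]
\item A unitary is \emph{monomial} if it is a permutation matrix times a diagonal matrix.
\end{itemize}
The positive constants $C,c$, and those implicit in $\lesssim$ and $\asymp$, may depend on $\delta\in(0,\frac12)$ and on the dimension $d$. Exponents denoted $a$ are absolute. All of them may change from line to line.

\subsection{Charge-conserving circuits}

Let $E$ be a set of pairs of sites. At each step we choose $e\in E$ uniformly and apply a Haar distributed element of $\cU_e=\mathrm U(1)\times\mathrm U(2)\times\mathrm U(1)$. Note that $\cU_e$ contains the swap of the two sites.

Fix $k\ge1$, and let $\mathcal R$ be a reference copy of $\cH^{\otimes k}$. For a closed subgroup $\Gamma\subset\cU_\Lambda$ and an operator $X$ on $\cH^{\otimes k}\otimes\mathcal R$, define the \emph{twirl}
\[
\Tw_\Gamma X=\int_\Gamma U^{\otimes k}X\,(U^{\otimes k})^*\,dU .
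\]
We write $\Tw_B$ for $\Tw_{\cU_B}$. One step of the circuit acts on $k$ copies as the channel
\[
\Phi=\frac1{|E|}\sum_{e\in E}\Tw_e .
\]
A state is $\delta$-dense if it is supported on $\cH_\delta^{\otimes k}\otimes\mathcal R$. The distance from a $k$-design after $s$ gates is
\[
\Delta_s=\sup_{\rho\ \delta\text{-dense}}\norm{\Phi^s\rho-\Tw_\Lambda\rho}_1 .
\]
This is the diamond distance, on $\cH_\delta^{\otimes k}$, between the circuit and a Haar distributed charge-conserving unitary.

\subsection{Examples}

We consider two geometries, each with its diffusive time scale $\td$.

\begin{example}\label{ex:box}
The box $\Lambda=[L]^d$, with $E$ the pairs of nearest neighbors. Here $\td=L^2$.
\end{example}

\begin{example}\label{ex:complete}
The complete graph, with $E$ the set of all pairs. Here $\td=1$.
\end{example}

\section{Multistep moves}\label{sec:moves}

In Sections \ref{sec:moves}--\ref{sec:dense} we fix a finite-dimensional unitary representation of $\cU_\Lambda$ and a vector $v$ in it. For a closed subgroup $\Gamma$, let $P_\Gamma$ be the orthogonal projection on the vectors fixed by $\Gamma$, and write $P_e=P_{\cU_e}$.

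\begin{defn}[Cost]
The \emph{cost} of $g\in\cU_\Lambda$ is $\cost(g)=\norm{gv-v}$. The cost of a set is the supremum of the costs of its elements.
\end{defn}

\begin{observation}\label{obs:cost}
We have $\cost(gh)\le\cost(g)+\cost(h)$ and $\cost(g^{-1})=\cost(g)$. For a closed subgroup $\Gamma$,
\[
\norm{v-P_\Gamma v}\le\cost(\Gamma)\le2\norm{v-P_\Gamma v}.
\]
If $\Gamma$ is the product of commuting closed subgroups $\Gamma_1,\dots,\Gamma_r$, then
$\norm{v-P_\Gamma v}^2\le\sum_l\norm{v-P_{\Gamma_l}v}^2$.
\end{observation}

A \emph{multistep move} for $g$ is a factorization of $g$ into elements whose cost is already under control. Most of our moves have the form $u^{-1}hu$: we prepare the configuration, act, and undo the preparation.

\begin{defn}[Matching groups]
A \emph{matching} $M$ is a set of disjoint pairs of configurations, the two members of a pair having the same number of particles. Its group is $K_M=\prod_{p\in M}\SU(p)$.
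\end{defn}

If a monomial unitary permutes the configurations by $\sigma$, it conjugates $K_M$ to $K_{\sigma M}$.

\begin{defn}[Mobile cluster]
A pair of sites $\{i,j\}$ is a \emph{mobile cluster} for $x$ if $x_i\ne x_j$. We denote by $K_{ij}$ the group of the matching made of all pairs $\{x,x^{ij}\}$ with $x_i\neq x_j$, and by $T_{ij}$ its diagonal subgroup.
\end{defn}

A mobile cluster holds a qubit, spanned by $10$ and $01$, and swap gates can carry it anywhere regardless of the rest of the configuration. An element of $K_{ij}$ rotates this qubit in a way that depends arbitrarily on all the other sites.

The next two lemmas bound the cost of a group by that of much smaller random subgroups.

\begin{lem}\label{lem:characters}
Let $T\subset\cU_\Lambda$ be a closed abelian group, $T_0\subset T$ a closed subgroup, and $H\subset T$ a random closed subgroup. Assume that each character of $T$ which is nontrivial on $T_0$ is nontrivial on $H$ with probability at least $\frac14$. Then $\cost(T_0)\le4\sup\cost(H)$.
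\end{lem}

\begin{proof}
Decomposing $v$ according to the characters of $T$ gives
$\E\norm{v-P_Hv}^2\ge\frac14\norm{v-P_{T_0}v}^2$. Apply Observation \ref{obs:cost}.
\end{proof}

For the second lemma we need the spectral gap of Kac's walk \cite{Maslen,CCL}. It says that in every unitary representation of $\SO(D)$,
\begin{equation}\label{eq:kac}
\sum_{p}(1-P_{\SO(p)})\ge c_0D\,(1-P_{\SO(D)}),
\end{equation}
where $p$ runs over the pairs of coordinates and $c_0>0$ is absolute.

\begin{lem}\label{lem:matching}
Let $W_1,\dots,W_r$ be disjoint sets of configurations, each with a fixed number of particles, and let $M$ be a random matching, each pair of which lies in one of these sets. Assume that for some $\kappa\in(0,1]$, every $l$, and all disjoint pairs $p,p'\subset W_l$,
\[
\Prob(p\in M)\ge\frac{\kappa}{|W_l|}\quad\text{and}\quad \Prob(p,p'\in M)\le\frac1{\kappa|W_l|^2},
\]
the first bound holding for every pair $p\subset W_l$. Then $\cost\big(\prod_l\SU(W_l)\big)\le C_\kappa\sup\cost(K_M)$.
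\end{lem}

\begin{proof}
It is enough to show that $\E(1-P_{K_M})\ge c_\kappa$ in every nontrivial irreducible representation of $\prod_l\SU(W_l)$. In such a representation some factor $\SU(W)$ has no fixed vector. Put $D=|W|$ and
\[
Q_p=1-P_{\SU(p)},\qquad R=\frac1D\sum_{p\subset W}Q_p .
\]

We first check that $R\ge c_1$ for an absolute $c_1>0$. Let $T$ be the diagonal subgroup of $\SU(W)$. A nontrivial character of $T$ is given by a nonconstant integer function on $W$, and is nontrivial on $T\cap\SU(p)$ for at least $D-1$ pairs $p$. Hence $R\ge\frac12(1-P_T)$. By \eqref{eq:kac}, also $R\ge c_0(1-P_{\SO(W)})$. The Cartan decomposition $\SU(W)=\SO(W)\,T\,\SO(W)$ and Observation \ref{obs:cost}, applied to an arbitrary vector $u$, give $\norm u^2\le c_1^{-1}\langle u,Ru\rangle$.

Now delete the pairs of $M$ outside $W$, and delete the others independently so that $\Prob(p\in M)=\kappa/D$ exactly. This can only decrease $1-P_{K_M}$. Let $N=\sum_{p\in M}Q_p$. Its terms commute, $NP_{K_M}=0$, and $\E N=\kappa R$.

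If $p$ and $p'$ are disjoint then $Q_pQ_{p'}\ge0$. If they share one element then $Q_pQ_{p'}+Q_{p'}Q_p\ge-Q_p-Q_{p'}$, and each $p$ meets fewer than $2D$ other pairs. Expanding $R^2$ we find
\[
\frac1{D^2}\sum_{p\cap p'=\emptyset}Q_pQ_{p'}\le R^2+2R .
\]
Therefore $\E N^2\le\kappa R+\kappa^{-1}(R^2+2R)\le C_\kappa R^2$. For any vector $u$,
\[
\kappa\norm u^2=\E\big\langle NR^{-1}u,(1-P_{K_M})u\big\rangle
\le C_\kappa^{1/2}\norm u\,\big(\E\norm{(1-P_{K_M})u}^2\big)^{1/2},
\]
which is the required bound.
\end{proof}

\section{Relaxation time in a small system}\label{sec:small}

We begin with a crude estimate, valid at all densities.

\begin{thm}\label{thm:small}
For every $B\subset\Lambda$,
\[
\norm{v-P_{\cK_B}v}^2\le C|B|^{a}\sum_{e\subset B}\norm{v-P_ev}^2,
\]
where the sum is over all pairs in $B$ and $C$ is absolute.
\end{thm}

\subsection{Proof}

Restricting the representation, we may take $B=\Lambda$. Let $\cM^2=\sum_e\norm{v-P_ev}^2$, so that every two-site gate costs at most $2\cM$.

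\begin{claim}\label{cl:doubling}
For all $i\ne j$, $\cost(K_{ij})\le Cn^a\cM$.
\end{claim}

\begin{proof}
For $S\subset\Lambda\setminus\{i,j\}$, let $K^S\subset K_{ij}$ consist of the elements whose rotation depends only on $x_S$. Its diagonal subgroup $T^S$ consists of the operators $e^{\ii\theta(x_S)Z}$, where $Z=x_i-x_j$. By the Euler angle decomposition,
\begin{equation}\label{eq:euler}
K^S=T^S\,(hT^Sh^{-1})\,T^S
\end{equation}
for a fixed gate $h\in\cK_{\{i,j\}}$. Thus $\cost(K^S)\le3\cost(T^S)+4\cM$. When $|S|\le1$ the function $\theta$ is affine, so an element of $T^S$ is a product of three two-site gates.

Let $S$ be the disjoint union of $S_1$ and $S_2$, and take $\{0,1\}$-valued functions $f(x_{S_1})$ and $g(x_{S_2})$. Choose $Y\in\cK_{\{i,j\}}$ with $YZY^{-1}=-Z$. The commutator of $e^{\ii\alpha fZ/2}\in K^{S_1}$ and $Y^g\in K^{S_2}$ is $e^{\ii\alpha fgZ}$. So the group $H=\{e^{\ii\alpha fgZ}:\alpha\in\mathbb R\}$ costs at most $2\cost(K^{S_1})+2\cost(K^{S_2})$.

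A nontrivial character of $T^S$ is a nonzero integer matrix $\chi(x_{S_1},x_{S_2})$. It is nontrivial on $H$ when $f\cdot\chi g\ne0$. If $f$ and $g$ are uniformly random, then $\chi g\ne0$ with probability at least $\frac12$, and given this, $f\cdot\chi g\neq0$ with probability at least $\frac12$. Lemma \ref{lem:characters} yields
\[
\cost(K^S)\le24\cost(K^{S_1})+24\cost(K^{S_2})+4\cM .
\]
The claim follows after $\lceil\log_2n\rceil$ halvings.
\end{proof}

\begin{claim}\label{cl:routing}
For every matching $M$ on $V_w$, $\cost(K_M)\le Cn^a\cM$.
\end{claim}

\begin{proof}
Consider the graph on $V_w$ with edges $\{x,x^{ij}\}$. Independently for each $\{x,y\}\in M$, choose $z\in V_w$ uniformly, and uniform geodesics from $x$ to $z$ and from $y$ to $z$. Erasing loops gives a simple path from $x$ to $y$ with at most $2n+1$ vertices.

Let $\pi_t(x,u)$ be the probability that the $t$-th vertex of the geodesic starting at $x$ is $u$. The row sums of $\pi_t$ are at most $1$. So are the column sums, since $\pi_t$ is invariant under permutations of the sites, which act transitively on $V_w$. Hence each vertex lies on at most $n+1$ paths in expectation. By Chernoff's bound and $|V_w|\le2^n$, the paths can be chosen so that each vertex lies on at most $6(n+1)$ of them. A greedy coloring then splits them into $Cn^2$ classes of vertex-disjoint paths.

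Fix a class. We move each $x$ along its path until it is adjacent to $y$, rotate the resulting pair, and move back. Each of these at most $4n+1$ steps belongs to the group of a matching made of edges of the graph, so it is a product of at most $n^2$ elements of the groups $K_{ij}$. Claim \ref{cl:doubling} finishes the proof.
\end{proof}

A uniformly random maximal matching of $V_w$ satisfies the assumption of Lemma \ref{lem:matching} with an absolute $\kappa$. Therefore $\cost(\SU(V_w))\le Cn^a\cM$, and summing over $w$ proves Theorem \ref{thm:small}. \qed

\section{Relaxation time at positive density}\label{sec:dense}

At positive density mobile clusters are abundant and can work in parallel. This reduces the polynomial factor to a polylogarithmic one.

\begin{thm}\label{thm:dense}
Fix $\delta$, let $B\subset\Lambda$ have size $m\ge m_0(\delta)$, and let $\cK_B^\delta$ be the product of the groups $\SU(V_w^B)$ over all $\delta$-dense $w$. Then
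\[
\norm{v-P_{\cK^\delta_B}v}^2\le C(\log m)^a\,\frac1m\sum_{e\subset B}\norm{v-P_ev}^2 .
\]
\end{thm}

\subsection{Proof}

Again we take $B=\Lambda$. The groups $\SU(V_w)$ are normal in $\cU_\Lambda$, so their projections commute with each other and with every $P_e$. Working on their joint eigenspaces, we see that it is enough to prove the inequality with $\cK_\Lambda^\delta$ replaced by a single $\SU(V_w)$. Fix a $\delta$-dense $w$, and now put
\[
\cM^2=\frac1n\sum_e\norm{v-P_ev}^2 .
\]
A set is called \emph{cheap} if it costs at most $C(\log n)^a\cM$. We have to show that $\SU(V_w)$ is cheap.

\subsubsection{Elementary moves}

Let $b=\lceil\log^2n\rceil$. A \emph{layer} is a group $\prod_l\cK_{S_l}$, where the sets $S_l$ are disjoint and have at most $6b$ sites.

\begin{claim}\label{cl:layers}
Permutations of the sites are cheap, and so are layers.
\end{claim}

\begin{proof}
Let $s_e$ be the swap on $e$. By \cite{DS81}, $\sum_e(1-s_e)\ge n(1-P_{\Sym(\Lambda)})$ in every representation of the symmetric group. Since $1-s_e\le2(1-P_e)$, we get $\cost(\Sym(\Lambda))\le3\cM$.

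Conjugate a layer by a uniformly random permutation of the sites. The sets $S_l$ contain at most $3bn$ pairs, and each becomes a uniform pair. By Theorem \ref{thm:small} and Observation \ref{obs:cost}, the expected squared cost of the conjugated layer is at most $Cb^a\cM^2$. Some conjugate is therefore cheap, and hence so is the layer.
\end{proof}

\subsubsection{Rotating a mobile cluster}

Let $K_{ij}^w$ and $T_{ij}^w$ be the subgroups of $K_{ij}$ and $T_{ij}$ that act only on $V_w$.

\begin{claim}\label{cl:hash}
The group $K_{ij}^w$ is cheap.
\end{claim}

\begin{proof}
As in \eqref{eq:euler}, it suffices to treat $T_{ij}^w$. We will construct a move that writes a random hash of the whole configuration next to the cluster.

Split $\Lambda$ into \emph{cells} of between $b$ and $2b$ sites. Arrange the cells as the vertices of a binary tree of depth $O(\log n)$, with $i$ and $j$ in the root. Let $q$ be a power of two in $[4n,8n)$. On the configurations of each cell fix a permutation $\gamma$ that conserves the number of particles and whose cycles have length $q$ or $1$. Configurations in the cycles of length $q$ are called \emph{active}. We choose $\gamma$ as follows.
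\begin{itemize}[leftmargin=*]
\item In a cell other than the root, fewer than $q$ configurations are inactive for each number of particles.
\item In the root, the same holds among the configurations with $x_i\ne x_j$, and the others are inactive. Moreover, $\gamma^{q/2}s=s^{ij}$ for active $s$. This can be arranged because these configurations come in pairs $\{s,s^{ij}\}$.
\end{itemize}
Give each configuration $s$ of a cell a label $\ell(s)\in\Z_q$, with $\ell(\gamma s)=\ell(s)+1$ if $s$ is active and $\ell(s)=0$ otherwise.

We place this structure at random, using a uniform permutation of $\Lambda\setminus\{i,j\}$. Fix $x\in V_w$ with $x_i\ne x_j$. A given cell of $x$ shows a prescribed configuration with probability at most $(1-\delta/2)^{b-2}$. Thus all cells of $x$ are active, except with probability
\begin{equation}\label{eq:active}
nq(2b+1)(1-\delta/2)^{b-2}=o(1).
\end{equation}

For each cell $c$ other than the root and each configuration $s$ of $c$, let $h_c(s)$ be independent and uniform in $\Z_q$. Below, $s_c$ is the current content of $c$. The move has two passes.
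\begin{enumerate}
\item Going down the tree level by level, apply to each cell the power of $\gamma$ with exponent $\sum_c\big(h_c(s_c)-\ell(s_c)\big)$, where $c$ runs over its children.
\item Going up the tree level by level, apply to each cell the power of $\gamma$ with exponent $\sum_c\ell(s_c)$, where $c$ runs over its children.
\end{enumerate}
Each level of each pass is realized by a monomial element of a layer, with phases chosen to make the determinants equal to $1$. The product $\Psi$ of these $O(\log n)$ elements is cheap.

Write the initial configuration as $(s,y)$, where $s$ is the content of the root. Let $\epsilon_c$ be the total exponent applied to the cell $c$. The first pass reads each child before it is changed, and the second reads it after all its changes. Therefore
\[
\epsilon_{c'}=\sum_{c\text{ child of }c'}\big(h_c(y_c)+\mathbf 1_{\{y_c\text{ active}\}}\,\epsilon_c\big).
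\]
It follows that the root ends in $\gamma^{h(y)}s$, where $h(y)$ is the sum of $h_c(y_c)$ over those cells $c$ for which all cells strictly between $c$ and the root are active.

Let $\theta$ range over the real functions of the root configuration with $\theta(s^{ij})=-\theta(s)$. The operators $e^{\ii\theta}$ belong to a layer. Hence the random group
\[
H=\{\Psi^{-1}e^{\ii\theta}\Psi\}=\big\{e^{\ii\theta(\gamma^{h(y)}s)}\big\}\subset T_{ij}
\]
is cheap. We check the assumption of Lemma \ref{lem:characters}.

A character of $T_{ij}$ has the form $e^{\ii\vartheta}\mapsto\exp\big(\frac\ii2\sum_x\chi(x)\vartheta(x)\big)$, where $\chi$ is integer valued and $\chi(x^{ij})=-\chi(x)$. If it is nontrivial on $T_{ij}^w$, then $\chi(x^0)\ne0$ for some $x^0\in V_w$. Condition on a placement for which all cells of $x^0=(s^0,y^0)$ are active. Put $\zeta=e^{2\pi\ii/q}$ and
\[
\alpha(y)=\sum_{r=0}^{q-1}\chi(\gamma^rs^0,y)\zeta^r=2\sum_{r=0}^{q/2-1}\chi(\gamma^rs^0,y)\zeta^r .
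\]
Since $q$ is a power of two, $1,\zeta,\dots,\zeta^{q/2-1}$ are linearly independent over $\mathbb Q$. So $\alpha(y^0)\ne0$.

For $\beta\in\Cx$ take $\theta(\gamma^rs^0)=\operatorname{Re}(\beta\zeta^r)$, and $\theta=0$ outside this cycle. The character takes the value $\exp\big(\frac\ii2\operatorname{Re}(\beta F)\big)$ on the corresponding element of $H$, where
\[
F=\sum_y\alpha(y)\zeta^{h(y)} .
\]
Now $F$ is a polynomial of degree at most $n$ in the independent variables $\zeta^{h_c(s)}$, each uniform on $q$ values. The monomial $\prod_c\zeta^{h_c(y^0_c)}$ involves every cell other than the root, so it arises from $y=y^0$ alone, and its coefficient is not zero. By the Schwartz--Zippel lemma, $\Prob(F=0)\le n/q\le\frac14$. Together with \eqref{eq:active}, this shows that the character is nontrivial on $H$ with probability at least $\frac12$.
\end{proof}

\subsubsection{Controlled permutations of the sites}

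Call $A\subset\Lambda$ a \emph{half} if $\big||A|-n/2\big|\le2$. For $g\in\Sym(A)$ and $S\subset\{0,1\}^{A^c}$, let $g_S$ permute the sites of $A$ by $g$ in the configurations $x\in V_w$ with $x_{A^c}\in S$, and fix all other configurations. Let $\cX$ be the set of $\delta/2$-dense configurations on $A^c$. The group $\Alt(A)^{\cX}$ acts on $V_w$ in the same manner, the permutation of $A$ being selected by $x_{A^c}$.

\begin{claim}\label{cl:controlled}
For every half $A$, the group $\Alt(A)^\cX$ is cheap.
\end{claim}

\begin{proof}
Suppose first that $i,j\in A^c$, that $S=S^{ij}$, and that $x_i\ne x_j$ throughout $S$. Let $u\in\Sym(A)$ be an involution. On each pair of sites exchanged by $u$, a gate in $\SU(2)$ diagonalizes the swap. The product of these gates lies in a layer. It conjugates $u_S$ to a diagonal matrix of signs which takes the same value at $x$ and $x^{ij}$, and equals $1$ if $x_i=x_j$ or $x\notin V_w$. This matrix belongs to $K_{ij}^w$, so $u_S$ is cheap. Every permutation is a product of two involutions, hence $g_S$ is cheap for all $g\in\Sym(A)$.

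Next, let $i,j,l\in A^c$ be distinct, and suppose only that $(x_i,x_j,x_l)=(1,0,0)$ throughout $S$. The sets $S$, $S^{ij}$ and $S^{il}$ are disjoint. Every $g\in\Alt(A)$ is a commutator $[g',g'']$ in $\Sym(A)$ \cite{Ore}, so
\[
g_S=\big[g'_{S\cup S^{ij}},\,g''_{S\cup S^{il}}\big]
\]
is cheap.

Finally, choose $(i,j,l)$ and $g\in\Alt(A)$ uniformly. Let $S$ contain each element of $\cX$ showing the pattern $(1,0,0)$ independently with probability $\frac12$. Consider an irreducible representation $\bigotimes_{x\in\cX}\varrho_x$ of $\Alt(A)^\cX$, with $\varrho_{x^0}$ nontrivial. With probability at least $c$, the configuration $x^0$ shows the pattern. In that case the average of $g_S$ over $S$ is a contraction times $O=\frac12(1+\varrho_{x^0}(g))$. For a unit vector $u$ we have $\E_g\norm{Ou}^2=\frac12$, so
\[
\E_{g,S}\operatorname{Re}\langle u,g_Su\rangle\le\E_g\norm{Ou}\le 2^{-1/2}.
\]
Summing over the irreducible components gives $\E\norm{v-g_Sv}^2\ge c\norm{v-P_{\Alt(A)^\cX}v}^2$, which proves the claim.
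\end{proof}

\subsubsection{Comparison with Kac's walk}

Let $I=\{r\in\Z:|r-w/2|\le\sqrt n\}$. For a half $A$ and $r\in I$, let $W_r^A=V_r^A\times V_{w-r}^{A^c}$.

\begin{claim}\label{cl:feistel}
For every half $A$, the group $\prod_{r\in I}\SU(W_r^A)$ is cheap.
\end{claim}

\begin{proof}
Write $W_r^A=X\times Y$ and $D=|X||Y|\le2^n$. Both factors consist of $\delta/2$-dense configurations, so $|X|,|Y|\ge e^{cn}$, and the alternating groups act transitively on them.

An \emph{$X$-round} applies a uniform element of the group in Claim \ref{cl:controlled}. A \emph{$Y$-round} does the same with $A$ and $A^c$ interchanged. For $t\in\{2,4\}$, let $\Omega$ be the set of $t$-tuples of distinct points of $X\times Y$. Let $G$ be the doubly stochastic kernel on $\Omega$ given by three independent rounds, of types $X,Y,X$.

Put $\varepsilon=12/\min(|X|,|Y|)$. After the first round the $X$-coordinates are distinct, except with probability $\varepsilon/2$. If they are, the second round makes the $Y$-coordinates independent and uniform, hence distinct except with probability $\varepsilon/2$. If they are, the third round resamples the $X$-coordinates independently and uniformly. Thus $G=G_1+G_2$, where $0\le G_1\le D^{-t}$ entrywise and $G_2\ge0$ has row sums at most $\varepsilon$. Consequently, entrywise,
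\[
G^m=\sum_{l<m}G_2^lG_1G^{m-1-l}+G_2^m\le\frac{D^{-t}}{1-\varepsilon}+\varepsilon^m\le\frac{5}{4|\Omega|}
\]
for a suitable $m=m(\delta)$. Write $|\Omega|G^m=\frac54-\psi$. Then $\psi\ge0$, and its rows and columns have mean $\frac14$. It follows that
\begin{equation}\label{eq:fourwise}
\tfrac{15}{16}\le|\Omega|\,G^{2m}\le\tfrac54 .
\end{equation}

Let $\sigma$ be the composition of these $6m$ rounds. It is cheap, and it acts on all the sets $W_r^A$ at once. Fix $i,j\in A$, and let $M_0$ consist of the pairs $\{x,x^{ij}\}$ in $\bigcup_{r\in I}W_r^A$. It covers a fraction at least $c$ of each of these sets. By \eqref{eq:fourwise}, the matching $\sigma M_0$ satisfies the assumption of Lemma \ref{lem:matching}. Its group is cheap by Claim \ref{cl:hash}.
\end{proof}

It remains to move particles between the two halves. Split $\Lambda$ into four sets $Q_1,\dots,Q_4$ whose sizes differ by at most one, and let $A=Q_1\cup Q_2$ and $A'=Q_1\cup Q_3$. Put $D=|V_w|$.

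By Stirling's formula, $|W_r^A|\asymp D/\sqrt n$ for $r\in I$. Likewise, if $w_1,\dots,w_4$ sum to $w$ and lie within $3\sqrt n$ of $w/4$, the number of configurations with $w_l$ particles in $Q_l$ for each $l$ is $\asymp Dn^{-3/2}$. Summing over the $w_1$ within $\sqrt n$ of $w/4$, we obtain
\[
|W_r^A\cap W_{r'}^{A'}|\gtrsim D/n,\qquad r,r'\in I .
\]
Choose subsets $C_{rr'}\subset W_r^A\cap W_{r'}^{A'}$, all of the same even size $N\asymp D/n$.

Let $M_1$ be the union, over $r'\in I$, of independent uniform perfect matchings of $\bigcup_{r\in I}C_{rr'}$. Independently, let $\sigma$ be a uniform permutation of each $W_r^A$, $r\in I$. By Claim \ref{cl:feistel}, used for $A'$ and for $A$, the group $K_{\sigma M_1}$ is cheap. For disjoint pairs $p,p'$ in $\bigcup_{r\in I}W_r^A$, summing over the possible values of $r'$ gives
\begin{align*}
\Prob(p\in\sigma M_1)&\asymp|I|\Big(\frac{N\sqrt n}{D}\Big)^2\frac1{|I|N}\asymp\frac1D,\\
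\Prob(p,p'\in\sigma M_1)&\lesssim|I|^2\Big(\frac{N\sqrt n}{D}\Big)^4\frac1{(|I|N)^2}\asymp\frac1{D^2}.
\end{align*}

Lastly, let $\pi$ be an independent uniform permutation of the sites. For any $x\in V_w$, the number of particles of $\pi^{-1}x$ in $A$ has variance at most $n/15$, and its mean is within $2$ of $w/2$. By Chebyshev's inequality, any given pair is mapped by $\pi^{-1}$ into $\bigcup_{r\in I}W_r^A$ with probability at least $\frac12$. So $\pi\sigma M_1$ satisfies the assumption of Lemma \ref{lem:matching} on the whole of $V_w$, and its group is cheap. This proves Theorem \ref{thm:dense}. \qed

\section{Logarithmic Sobolev inequality}\label{sec:lsi}

We now return to states on $\cH^{\otimes k}\otimes\mathcal R$. Let $S(\rho)=-\tr\rho\log\rho$ and $\Ent(\sigma|\omega)=\tr\sigma(\log\sigma-\log\omega)$. Recall that
\begin{equation}\label{eq:entdiff}
\Ent(\rho|\Tw_\Gamma\rho)=S(\Tw_\Gamma\rho)-S(\rho).
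\end{equation}
For the standard entropy and trace inequalities used below we refer to \cite{Wilde}.

Conjugation by $U^{\otimes k}$ is a unitary representation of $\cU_\Lambda$ on the space of operators with the Hilbert--Schmidt norm $\norm\cdot_2$. In this representation $P_\Gamma=\Tw_\Gamma$. We will apply the preceding sections to the vector $v=\sqrt\rho$, and we write
\[
\cD_B(\rho)=\norm{\sqrt\rho-\Tw_B\sqrt\rho}_2^2 .
\]

\begin{thm}\label{thm:lsi}
Fix $\delta$, and let $n\ge n_0(\delta)$ and $1\le k\le2^{\sqrt n}$. For every $\delta$-dense state $\rho$,
\[
\Ent(\rho|\Tw_\Lambda\rho)\le Ck\log(nk)(\log n)^a\,\frac1n\sum_{e\subset\Lambda}\cD_e(\rho)+\frac C{nk},
\]
where the sum is over all pairs of sites.
\end{thm}

\subsection{Proof}

\subsubsection{Comparison argument}

The first lemma compares entropy with the quantities $\cD_B$.

\begin{lem}\label{lem:hellinger}
Let $\Gamma'\subset\Gamma$ be closed subgroups of $\cU_\Lambda$, let $\rho$ be a state, and put $\cD=\norm{\sqrt\rho-\Tw_\Gamma\sqrt\rho}_2^2$.
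\begin{enumerate}
\item $\Ent(\rho|\Tw_\Gamma\rho)\ge\cD$.
\item If $\Tw_{\Gamma'}\rho\le A\,\Tw_\Gamma\rho$ for some number $A$, then for all $\eta\in(0,\frac12]$,
\[
\Ent(\Tw_{\Gamma'}\rho\,|\,\Tw_\Gamma\rho)\le C\log(A/\eta)\,\cD+\eta .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\sigma$ and $\omega$ be states with eigenvalues $\sigma_i,\omega_j$ and eigenvectors $\xi_i,\xi'_j$, such that the support of $\sigma$ is contained in that of $\omega$. Following \cite{NS}, put $\mu_{ij}=\omega_j|\langle\xi_i,\xi'_j\rangle|^2$, and $r_{ij}=\sigma_i/\omega_j$ when $\mu_{ij}>0$. With $\varphi(r)=r\log r-r+1$,
\[
\Ent(\sigma|\omega)=\sum\mu\,\varphi(r),\qquad
\norm{\sqrt\sigma-\sqrt\omega}_2^2=\sum\mu\,(\sqrt r-1)^2,\qquad
\tr\sigma^2\omega^{-1}=\sum\mu\,r^2 .
\]

For (1), take $\sigma=\rho$ and $\omega=\Tw_\Gamma\rho$. The support condition holds because $\Tw_\Gamma\rho$ is an average over a neighborhood of the identity and more. Since $\varphi(r)\ge(\sqrt r-1)^2$, we have $\Ent(\rho|\omega)\ge\norm{\sqrt\rho-\sqrt\omega}_2^2$. This is at least $\cD$, because $\sqrt\omega$ is fixed by $\Gamma$.

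For (2), take $\sigma=\Tw_{\Gamma'}\rho$ and the same $\omega$. The assumption gives $\norm{\sigma^{1/2}\omega^{-1}\sigma^{1/2}}\le A$, hence $\tr\sigma^2\omega^{-1}\le A$. Let $R=(A/\eta)^2\ge4$. For $r\le R$ we have $\varphi(r)\le C\log R\,(\sqrt r-1)^2$, and for $r>R$ we have $\varphi(r)\le r^2/\sqrt R$. Therefore
\[
\Ent(\sigma|\omega)\le C\log(A/\eta)\,\norm{\sqrt\sigma-\sqrt\omega}_2^2+\eta .
\]
The square root is operator concave, so $\sqrt\sigma\ge\Tw_{\Gamma'}\sqrt\rho$ and $\sqrt\omega\ge\Tw_\Gamma\sqrt\rho$. Thus
\[
\tr\sqrt\sigma\sqrt\omega\ge\tr\big(\Tw_{\Gamma'}\sqrt\rho\;\Tw_\Gamma\sqrt\rho\big)=\norm{\Tw_\Gamma\sqrt\rho}_2^2=1-\cD,
\]
that is, $\norm{\sqrt\sigma-\sqrt\omega}_2^2\le2\cD$.
\end{proof}

In order to verify the assumption in (2) we compare Choi matrices. View a random matrix $X$ as a random vector of a space $\mathfrak m$ of matrices, with the Hilbert--Schmidt inner product, and put
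\[
J(X)=\E\,|X^{\otimes k}\rangle\langle X^{\otimes k}| .
\]
This operator is supported on the symmetric subspace $\Sym^k\mathfrak m$. By Choi's theorem, $J(X)\le A\,J(Y)$ implies
\begin{equation}\label{eq:choi}
\E\,X^{\otimes k}\rho\,(X^{\otimes k})^*\le A\;\E\,Y^{\otimes k}\rho\,(Y^{\otimes k})^*
\end{equation}
for every $\rho\ge0$, also in the presence of additional systems. The following estimate is a standard consequence of Schur--Weyl duality; compare \cite{BHH,SHH}.

\begin{lem}\label{lem:choi}
Let $U=\bigoplus_lU_l$, where the $U_l$ are independent Haar unitaries of dimensions $D_l\ge2k$. Let $\mathfrak m=\bigoplus_l\End(\Cx^{D_l})$, and let $W$ be the operator on $\mathfrak m$ that multiplies the $l$-th summand by $1/D_l$. Then on $\Sym^k\mathfrak m$,
\[
2^{-k}k!\,W^{\otimes k}\le J(U)\le2^kk!\,W^{\otimes k}.
\]
\end{lem}

\begin{proof}
Consider first a single summand, of dimension $D$. Then $\Sym^k\mathfrak m=\bigoplus_{\lambda\vdash k}\mathcal V_\lambda\otimes\mathcal V_\lambda^*$, with $\mathcal V_\lambda$ the irreducible representations of $\mathrm U(D)$. The $\lambda$-component of $U^{\otimes k}$ has squared norm $f_\lambda\dim\mathcal V_\lambda$, where $f_\lambda$ is the dimension of the corresponding representation of the symmetric group. By Schur orthogonality and the hook content formula, $J(U)$ acts on this component as the scalar
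\[
\frac{f_\lambda}{\dim\mathcal V_\lambda}=\frac{k!}{\prod_{(i,j)\in\lambda}(D+j-i)} .
\]

In general $\Sym^k\mathfrak m$ is the sum, over $(k_l)$ with $\sum k_l=k$, of the spaces $\bigotimes_l\Sym^{k_l}\End(\Cx^{D_l})$. The components of $U^{\otimes k}$ are $(k!/\prod k_l!)^{1/2}\bigotimes_lU_l^{\otimes k_l}$, and they are uncorrelated because the $U_l$ have independent uniform phases. So the eigenvalues of $J(U)$ on such a space are $k!/\prod_l\prod_{(i,j)\in\lambda_l}(D_l+j-i)$, with $\lambda_l\vdash k_l$. Each factor in the denominator lies between $D_l/2$ and $2D_l$.
\end{proof}

\subsubsection{Random blocks}

In this subsection and the next, put
\[
b=\lceil100\,\delta^{-2}\log(nk)\rceil,\qquad\theta=(nk)^{-30}.
\]
For large $n$ we have $m_0(\delta/2)\le b\le n$. Split $\Lambda$ into two parts whose sizes differ by at most one, split these again, and continue until all parts have between $b$ and $2b$ sites. The sets appearing in this procedure are called \emph{blocks}, and the smallest ones are \emph{leaves}. There are at most $n$ blocks, on at most $\log_2n$ levels. The two parts of a block $B$ which is not a leaf are denoted $B'$ and $B''$.

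\begin{defn}
A configuration is \emph{regular} if its restriction to every block is $\delta/2$-dense, and if for every block $B$ which is not a leaf, its particle numbers $w',w''$ in $B',B''$ satisfy
\begin{equation}\label{eq:split}
|V_{w'}^{B'}|\,|V_{w''}^{B''}|\ge\theta\,|V_{w'+w''}^B| .
\end{equation}
A state is regular if it is supported on the span of the $k$-tuples of regular configurations, tensored with $\mathcal R$.
\end{defn}

Note that $|V_w^B|\ge2^{\delta b/2}\ge2k$ for every block $B$ and every $\delta/2$-dense $w$.

\begin{claim}\label{cl:blocks}
Given a $\delta$-dense state $\rho$, one can choose the blocks and a regular state $\rho'$ so that $\norm{\rho-\rho'}_1\le2(nk)^{-12}$ and
\begin{equation}\label{eq:energy}
\sum_B\frac1{|B|}\sum_{e\subset B}\cD_e(\rho)\le C\log n\cdot\frac1n\sum_{e\subset\Lambda}\cD_e(\rho).
\end{equation}
\end{claim}

\begin{proof}
Relabel the sites by a uniformly random permutation, and fix a $\delta$-dense configuration. By Hoeffding's inequality for sampling without replacement, a given block fails to be $\delta/2$-dense with probability at most $2e^{-\delta^2b/2}$. Given $B$ and its number of particles, the probability of the split $(w',w'')$ is $|V_{w'}^{B'}||V_{w''}^{B''}|/|V_{w'+w''}^B|$. Hence \eqref{eq:split} fails with probability at most $(n+1)\theta$.

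Let $\Pi$ be the projection on the regular $k$-tuples, and $p=\tr(1-\Pi)\rho$. Summing over the blocks and the $k$ copies gives $\E p\le(nk)^{-27}$. Each level contributes at most $\frac2n\sum_e\cD_e(\rho)$ to the expectation of the left side of \eqref{eq:energy}. By Markov's inequality some labeling satisfies both \eqref{eq:energy} and $p\le(nk)^{-24}$. Take $\rho'=\Pi\rho\Pi/(1-p)$. The gentle measurement lemma gives $\norm{\rho-\rho'}_1\le2\sqrt p$.
\end{proof}

Let $\Tw_B^-=\Tw_{B'}\Tw_{B''}$ if $B$ is not a leaf, and let $\Tw_B^-$ be the identity if it is. In both cases this is the twirl over a subgroup of $\cU_B$. The next bound does not deteriorate with the size of $B$.

\begin{claim}\label{cl:index}
If $\rho'$ is regular, then $\Tw_B^-\rho'\le(nk)^{Ck}\,\Tw_B\rho'$ for every block $B$.
\end{claim}

\begin{proof}
Let $U$ be Haar distributed in $\cU_B$ and restricted to the $\delta/2$-dense sectors, with $\mathfrak m$ and $W$ as in Lemma \ref{lem:choi}. Since $\rho'$ is regular, $\Tw_B\rho'=\E\,U^{\otimes k}\rho'(U^{\otimes k})^*$.

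If $B$ is a leaf, let $X$ be the projection on these sectors. Then $\norm X_2^2\le2^{|B|}$ and $W\ge2^{-|B|}$. On $\Sym^k\mathfrak m$ this gives
\[
J(X)\le4^{k|B|}W^{\otimes k}\le(2\cdot4^{2b})^kJ(U).
\]

Otherwise define $U',W'$ and $U'',W''$ in the same way for $B'$ and $B''$. By Lemma \ref{lem:choi},
\[
J(U'\otimes U'')=J(U')\otimes J(U'')\le4^k(k!)^2\,(W'\otimes W'')^{\otimes k}.
\]
Let $X$ be obtained from $U'\otimes U''$ by keeping only the summands $(w',w'')$ that satisfy \eqref{eq:split}. This operation is an orthogonal projection in the space of matrices, and it commutes with $W'\otimes W''$. The retained summands are mutually orthogonal subspaces of $\mathfrak m$, and on each of them $W'\otimes W''\le\theta^{-1}W$ as scalars, by \eqref{eq:split}. Since $J(X)$ is supported on $\Sym^k\mathfrak m$, the lower bound in Lemma \ref{lem:choi} gives
\[
J(X)\le4^k(k!)^2\theta^{-k}\,W^{\otimes k}\big|_{\Sym^k\mathfrak m}\le8^kk!\,\theta^{-k}J(U).
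\]

In both cases $\Tw_B^-\rho'=\E\,X^{\otimes k}\rho'(X^{\otimes k})^*$ by regularity, and \eqref{eq:choi} applies.
\end{proof}

\begin{claim}\label{cl:gap}
If $\rho'$ is regular, then for every block $B$,
\[
\cD_B(\rho')\le C(\log n)^a\,\frac1{|B|}\sum_{e\subset B}\cD_e(\rho').
\]
\end{claim}

\begin{proof}
By Theorem \ref{thm:dense}, it suffices to show that the twirl $X$ of $\sqrt{\rho'}$ over $\cK_B^{\delta/2}$ is fixed by all of $\cU_B$. The sectors that are not $\delta/2$-dense do not meet the support of $X$. A scalar $e^{\ii\alpha}$ on a dense sector $V_w^B$ multiplies each matrix element of $X$ by $e^{\ii\alpha r}$, for some integer $r$ with $|r|\le k$. The group $\SU(V_w^B)$ contains the scalar $e^{2\pi\ii/|V_w^B|}$, and $|V_w^B|>k$. So only the elements with $r=0$ can be nonzero, and $X$ is fixed by these scalars as well.
\end{proof}

\subsubsection{Summing over the blocks}

Take the blocks and the state $\rho'$ of Claim \ref{cl:blocks}. We pass from $\rho'$ to $\Tw_\Lambda\rho'$ by twirling over one block at a time, starting with the leaves and going up level by level. The step associated with $B$ changes $\Xi\Tw_B^-\rho'$ into $\Xi\Tw_B\rho'$, where $\Xi$ is a product of twirls over blocks disjoint from $B$. Since $\Xi$ commutes with $\Tw_B$, equation \eqref{eq:entdiff} and the data processing inequality show that the entropy increases by
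\[
\Ent(\Xi\Tw_B^-\rho'\,|\,\Xi\Tw_B\rho')\le\Ent(\Tw_B^-\rho'\,|\,\Tw_B\rho').
\]
We sum over the steps, and apply Lemma \ref{lem:hellinger}(2) with $\eta=(nk)^{-2}$ together with Claims \ref{cl:index} and \ref{cl:gap}:
\begin{align*}
\Ent(\rho'|\Tw_\Lambda\rho')&\le\sum_B\Big(Ck\log(nk)\,\cD_B(\rho')+(nk)^{-2}\Big)\\
&\le Ck\log(nk)(\log n)^a\sum_B\frac1{|B|}\sum_{e\subset B}\cD_e(\rho')+\frac1{nk}.
\end{align*}

It remains to replace $\rho'$ by $\rho$. The dimension of the space is $4^{nk}$, so \eqref{eq:entdiff} and Fannes' inequality show that the left side changes by at most $C(nk)^{-10}$. On the right side, the Powers--St{\o}rmer inequality $\norm{\sqrt\rho-\sqrt{\rho'}}_2^2\le\norm{\rho-\rho'}_1$ gives
\[
\cD_e(\rho')\le2\cD_e(\rho)+4(nk)^{-12}.
\]
The weights $1/|B|$ in the double sum add up to at most $n\log_2n$, so the total error is at most $C/(nk)$. Inequality \eqref{eq:energy} now completes the proof of Theorem \ref{thm:lsi}. \qed

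\section{Design time}\label{sec:design}

We can now state and prove the main result.

\begin{thm}\label{thm:design}
Fix $\delta\in(0,\frac12)$, and consider the circuit of Example \ref{ex:box} or Example \ref{ex:complete} on $n\ge n_0(\delta,d)$ sites. Let $1\le k\le2^{\sqrt n}$ and $\varepsilon\in(0,\frac12]$. Then $\Delta_s\le\varepsilon$ as soon as the number of gates per site satisfies
\[
\frac sn\ge C\,\td\,k\,(\log nk)^a\log(1/\varepsilon).
\]
\end{thm}

\begin{rem}
The dependence on $n$ is optimal up to the power of the logarithm. Discarding copies, it is enough to check this for $k=1$. On basis states $\Phi$ is then the exclusion process that exchanges the two ends of a random edge with probability $\frac12$, and $\Tw_\Lambda$ produces its equilibrium measure. At half filling this process needs at least $cn\td\log n$ steps to mix. This follows from the eigenfunction method of \cite{Wilson} on the box, and from the coupon collector bound on the complete graph.
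\end{rem}

\subsection{Proof}

We first compare the given graph with the complete graph.

\begin{claim}\label{cl:paths}
For every state $\rho$,
\[
\frac1n\sum_{e\subset\Lambda}\cD_e(\rho)\le Cn\td\cdot\frac1{|E|}\sum_{e\in E}\cD_e(\rho).
\]
\end{claim}

\begin{proof}
This is immediate on the complete graph. On the box, join each pair $\{i,j\}$ by the path that adjusts the coordinates in order. It has at most $dL$ edges. A gate on $\{i,j\}$ is performed by swapping $i$ along the path until it is adjacent to $j$, applying the gate there, and swapping back. Observation \ref{obs:cost} with $v=\sqrt\rho$ and the Cauchy--Schwarz inequality give
\[
\cD_{\{i,j\}}(\rho)\le16dL\sum_{e\text{ in the path}}\cD_e(\rho).
\]
Each edge lies on at most $L^{d+1}$ paths, and $|E|\le dn$.
\end{proof}

Let $\rho$ be $\delta$-dense. Then so is $\rho_s=\Phi^s\rho$, and $\Tw_\Lambda\rho_s=\Tw_\Lambda\rho$. Put
\[
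H_s=\Ent(\rho_s|\Tw_\Lambda\rho)=S(\Tw_\Lambda\rho)-S(\rho_s),
\]
so that $H_0\le2nk$. By concavity of $S$, equation \eqref{eq:entdiff} and Lemma \ref{lem:hellinger}(1),
\[
H_s-H_{s+1}\ge\frac1{|E|}\sum_{e\in E}\Ent(\rho_s|\Tw_e\rho_s)\ge\frac1{|E|}\sum_{e\in E}\cD_e(\rho_s).
\]
Theorem \ref{thm:lsi} and Claim \ref{cl:paths} then give
\[
H_s-H_{s+1}\ge\frac1A\Big(H_s-\frac C{nk}\Big),\qquad A=Cn\td\,k\log(nk)(\log n)^a .
\]
After $s_0=\lceil2A\log(nk)\rceil$ steps we have $H_{s_0}\le C/(nk)$. By Pinsker's inequality, $\Delta_{s_0}\le\frac12$ for $n$ large.

Finally, $\Phi\Tw_\Lambda=\Tw_\Lambda\Phi=\Tw_\Lambda$, so $\Phi^{rs_0}-\Tw_\Lambda=(\Phi^{s_0}-\Tw_\Lambda)^r$. All these maps preserve the operators supported on $\cH_\delta^{\otimes k}$, and the diamond norm is submultiplicative. Hence $\Delta_{rs_0}\le2^{-r}$. Since $\Delta_s$ is nonincreasing in $s$, Theorem \ref{thm:design} follows. \qed

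\section{Questions}

\begin{itemize}[leftmargin=*]
\item We have not tried to optimize the power of the logarithm. For fixed $k$, is the design time of order $\td\log n$, and is there a cutoff?
\item In Theorem \ref{thm:design} the factors $k$ and $\td$ multiply each other. Could the true dependence be closer to their sum?
\item The proof uses the entropy produced by each edge separately. Does the same bound hold for brickwork circuits, in which the gates follow a fixed schedule?
\item Can the diamond norm be replaced by relative error, which would also cover adaptive uses of the circuit?
\item On the whole Hilbert space, is the design time within logarithmic factors of the relaxation time studied in \cite{Yada}?
\item Section \ref{sec:lsi} needs only a relaxation time estimate and the fact that a random split of a block is rarely atypical. Does the argument extend to $\SU(2)$ symmetry?
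\end{itemize}

\begin{thebibliography}{99}

\bibitem{BaerHaah} T. Baer and J. Haah. Random unitary circuits with constant spectral gap. arXiv:2607.20919, 2026.

\bibitem{Barrington} D. A. Barrington. Bounded-width polynomial-size branching programs recognize exactly those languages in $\mathrm{NC}^1$. \emph{J. Comput. System Sci.} 38, 1989.

\bibitem{BenOrCleve} M. Ben-Or and R. Cleve. Computing algebraic formulas using a constant number of registers. \emph{SIAM J. Comput.} 21, 1992.

\bibitem{BHH} F. Brand\~ao, A. Harrow and M. Horodecki. Local random quantum circuits are approximate polynomial-designs. \emph{Comm. Math. Phys.} 346, 2016.

\bibitem{CCL} E. Carlen, M. Carvalho and M. Loss. Determination of the spectral gap for Kac's master equation and related stochastic evolution. \emph{Acta Math.} 191, 2003.

\bibitem{CHHLMT} C.-F. Chen, J. Haah, J. Haferkamp, Y. Liu, T. Metger and X. Tan. Incompressibility and spectral gaps of random circuits. arXiv:2406.07478, 2024.

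\bibitem{DSC93} P. Diaconis and L. Saloff-Coste. Comparison techniques for random walk on finite groups. \emph{Ann. Probab.} 21, 1993.

\bibitem{DSC96} P. Diaconis and L. Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. \emph{Ann. Appl. Probab.} 6, 1996.

\bibitem{DS81} P. Diaconis and M. Shahshahani. Generating a random permutation with random transpositions. \emph{Z. Wahrsch. Verw. Gebiete} 57, 1981.

\bibitem{GaoRouze} L. Gao and C. Rouz\'e. Complete entropic inequalities for quantum Markov chains. \emph{Arch. Ration. Mech. Anal.} 245, 2022.

\bibitem{HFCL} S. Hearth, M. Flynn, A. Chandran and C. Laumann. Unitary $k$-designs from random number-conserving quantum circuits. \emph{Phys. Rev. X} 15, 021022, 2025, and erratum.

\bibitem{Kassabov} M. Kassabov. Symmetric groups and expander graphs. \emph{Invent. Math.} 170, 2007.

\bibitem{Knabe} S. Knabe. Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets. \emph{J. Stat. Phys.} 52, 1988.

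\bibitem{LaRacuente} N. LaRacuente. Quantum relative entropy decay composition yields shallow, unstructured $k$-designs. Preprint, 2025.

\bibitem{LZL} Z. Li, H. Zheng and Z.-W. Liu. Efficient quantum pseudorandomness under conservation laws. arXiv:2411.04893, 2024.

\bibitem{LiangZhu} Y. Liang and H. Zhu. The diffusive spectral gap of the qubit eSWAP chain. arXiv:2610.05152, 2026.

\bibitem{LHM} H. Liu, A. Hulse and I. Marvian. Unitary designs from random symmetric quantum circuits. arXiv:2408.14463, 2024.

\bibitem{LQSYZ} C. Lu, M. Qin, F. Song, P. Yao and M. Zhao. Quantum pseudorandom scramblers. \emph{Theory of Cryptography Conference}, 2024.

\bibitem{LuYau} S. L. Lu and H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. \emph{Comm. Math. Phys.} 156, 1993.

\bibitem{LubyRackoff} M. Luby and C. Rackoff. How to construct pseudorandom permutations from pseudorandom functions. \emph{SIAM J. Comput.} 17, 1988.

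\bibitem{Marvian} I. Marvian. Restrictions on realizable unitary operations imposed by symmetry and locality. \emph{Nature Phys.} 18, 2022.

\bibitem{Maslen} D. Maslen. The eigenvalues of Kac's master equation. \emph{Math. Z.} 243, 2003.

\bibitem{MSSY} Y. Mitsuhashi, R. Suzuki, T. Soejima and N. Yoshioka. Unitary designs of symmetric local random circuits. \emph{Phys. Rev. Lett.} 134, 180404, 2025.

\bibitem{NaorNaor} J. Naor and M. Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Comput.} 22, 1993.

\bibitem{NS} M. Nussbaum and A. Szko{\l}a. The Chernoff lower bound for symmetric quantum hypothesis testing. \emph{Ann. Statist.} 37, 2009.

\bibitem{Ore} O. Ore. Some remarks on commutators. \emph{Proc. Amer. Math. Soc.} 2, 1951.

\bibitem{SHH} T. Schuster, J. Haferkamp and H.-Y. Huang. Random unitaries in extremely low depth. arXiv:2407.07754, 2024.

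\bibitem{Shapira} A. Shapira. Noncooperative models of kinetically constrained lattice gases. arXiv preprint, January 2023.

\bibitem{VB} L. Valiant and G. Brebner. Universal schemes for parallel communication. \emph{Proc. 13th ACM Symposium on Theory of Computing}, 1981.

\bibitem{Wilde} M. Wilde. \emph{Quantum Information Theory}, 2nd edition. Cambridge University Press, 2017.

\bibitem{Wilson} D. B. Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14, 2004.

\bibitem{Yada} T. Yada. Optimal scaling of unitary design formation in $U(1)$-symmetric random circuits: a bottleneck slower than charge transport. arXiv:2609.39458, 2026.

\end{thebibliography}

\end{document}
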